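\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\bs}{\backslash}
\newcommand{\La}{\Lambda}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fo}{\mathfrak o}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Rel}{\operatorname{Re}}
\newcommand{\mm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{thm}{Theorem}[section]
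\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The Ginzburg--Rallis conjecture for all cuspidal representations of $\GL_6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the completed twisted exterior cube $L$-function of a cuspidal representation of $\GL_6$ is nonzero at the center if and only if a Ginzburg--Rallis period is nonzero on $\GL_3(D)$ for some quaternion algebra $D$, which is then unique. The number field is arbitrary, and nothing is assumed about the local components.
\end{abstract}
\maketitle

\section*{Introduction}

Fix a number field $F$, with adele ring $\A$, and a nontrivial character $\psi$ of $F\bs\A$. Let $\pi$ be a unitary cuspidal representation of $\GL_6(\A)$ with central character $\omega_\pi$, and let $\chi$ be a Hecke character with $\omega_\pi\chi^2=1$. Let $D$ be a quaternion algebra over $F$, possibly split, with reduced norm $q$ and reduced trace $\tr$. At most one cuspidal representation $\pi_D$ of $\GL_3(D)(\A)$ agrees with $\pi$ at almost all places \cite{BR}. The Ginzburg--Rallis period of $\varphi\in\pi_D$ is
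\[
\cP_D(\varphi)=\int_{\A^\times D^\times\bs D_\A^\times}\int_{(D\bs D_\A)^3}
\varphi\left(\begin{pmatrix}1&x&z\\&1&y\\&&1\end{pmatrix}\begin{pmatrix}h&&\\&h&\\&&h\end{pmatrix}\right)\psi(\tr x+\tr y)\chi(q(h))\,dx\,dy\,dz\,dh.
\]
Ginzburg and Rallis \cite{GR} conjectured that these periods detect the central value of the exterior cube $L$-function. We prove the conjecture in the form stated by Pollack, Wan and Zydor \cite{PWZ}, and we also allow the twist by $\chi$. As there, $L(s,\pi,\La^3\otimes\chi)$ is the completed $L$-function of \cite{Sha}.

\begin{thm}\label{main}
The function $L(s,\pi,\La^3\otimes\chi)$ is holomorphic at $s=\frac12$, and the following conditions are equivalent.
\begin{enumerate}
\item $L(\frac12,\pi,\La^3\otimes\chi)\ne0$.
\item For some $D$, the representation $\pi_D$ exists and $\cP_D$ is nonzero on it.
\end{enumerate}
There is at most one $D$ as in (2).
\end{thm}

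The closest earlier result is the main theorem of \cite{PWZ}, which gives (2)$\Rightarrow$(1) when $D$ is split, $\chi=1$ and $L(\frac32,\pi,\La^3)\neq0$. For the local models see \cite{JSZ,Wan}.

\subsection{The strategy of the proof}
Let $\nu$ be the similitude character of $\GSp_6$ and $P$ its Siegel parabolic subgroup. Let $I(s)$ be the normalized induction of $\delta_P^{(2s-1)/4}$, and $E(g,\Phi_s)$ the Eisenstein series of a holomorphic section. Ginzburg and Rallis (see \cite{GR}, and also \cite{Zha}) proved that for factorizable data and a large finite set of places $S$,
\begin{equation}\label{euler}
\begin{split}
Z(s,\varphi,\Phi)&:=\int_{\A^\times\GSp_6(F)\bs\GSp_6(\A)}\varphi(g)\chi(\nu(g))E(g,\Phi_s)\,dg\\
&=\frac{L^S(s,\pi,\La^3\otimes\chi)}{\zeta^S(2s+1)\zeta^S(4s)}\prod_{v\in S}Z_v(s,W_v,\Phi_v).
\end{split}
\end{equation}
The known bounds towards the Ramanujan conjecture allow both the local integrals and the local $L$-factors to have poles at $s=\frac12$. We avoid a temperedness hypothesis by showing that these poles have the same order.

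\begin{thm}\label{local}
For every place $v$, the quotient $Z_v(s,W_v,\Phi_v)/L(s,\pi_v,\La^3\otimes\chi_v)$ is holomorphic at $s=\frac12$ for all data, and nonzero there for some data.
\end{thm}

The Eisenstein series is holomorphic at $s=\frac12$. One has $I(\frac12)=\bigoplus_{\mathbb D}\Pi(\mathbb D)$, where $\mathbb D=(D_v)$ runs over the collections of local quaternion algebras that are split almost everywhere, and $\Pi(\mathbb D)=\bigotimes_v\Pi(D_v)$. The Eisenstein series vanishes on $\Pi(\mathbb D)$ unless $\mathbb D$ comes from an algebra $D$ over $F$ \cite[Theorem 4.2]{HK}.

\begin{thm}\label{global}
The form $Z(\frac12,\cdot,\cdot)$ is nonzero on $\pi\otimes\Pi(D)$ if and only if $\pi_D$ exists and $\cP_D$ is nonzero on it.
\end{thm}

\begin{cor}
Theorem \ref{main} follows from Theorems \ref{local} and \ref{global}.
\end{cor}

\begin{proof}
By \eqref{euler} and Theorem \ref{local}, the completed $L$-function is holomorphic at $\frac12$, and $Z(\frac12,\cdot,\cdot)$ is its value times a product of nonzero local forms. With Theorem \ref{global} this gives the equivalence. Suppose that $D$ and $D'$ both satisfy (2), and that $D_v\not\simeq D'_v$. As $Z(\frac12,\cdot,\cdot)$ is a product, it is nonzero on the collection obtained from $D$ by changing the single component $D_v$ to $D'_v$. That collection is not global, a contradiction.
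\end{proof}

This outline is the one used by Harris and Kudla \cite{HK} for triple products, and it was suggested for $\GL_6$ in \cite{GR}. In \cite{HK} the Shimizu lift provides the passage to the inner form. We use instead a comparison of two relative trace formulas, one on $\GL_6$ involving a theta series, and one of Kuznetsov type on $\GL_3(D)$. Its fundamental lemma is proved by Jacquet's method \cite{J1,J2}, which combines an inversion formula for orbital integrals with an uncertainty principle. We isolate $\pi$ by the pole of a Rankin--Selberg $L$-function, in the spirit of Langlands' ``Beyond endoscopy''.

\begin{rmk}
Proposition \ref{identity} is an exact formula for the periods, whose local terms are the integrals $Z_v$. We do not compare these with the integrals of matrix coefficients in the refined conjecture of \cite{WZ}.
\end{rmk}

\subsection{Structure of the paper}
Section \ref{sec:prelim} fixes notation and recalls the Siegel--Weil formula. Theorem \ref{local} is proved in Section \ref{sec:local}, and the fundamental lemma in Section \ref{sec:orbital}. Section \ref{sec:global} deduces Theorem \ref{global}, granting Proposition \ref{support} on the supports of certain distributions, and ends with a consequence for the residual spectrum of $\mathrm E_6$. Section \ref{sec:support} proves Proposition \ref{support}.

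\section{Preliminaries on groups and theta series}\label{sec:prelim}

\subsection{General notations}
We write $[L]=L(F)\bs L(\A)$, $G=\GL_6$ and $G_D=\GL_3(D)$. In $\GL_n(D)$, let $U$ and $U^-$ be the upper and lower unipotent subgroups, with characters
\[
\xi(u)=\psi\Big(\sum\tr u_{i,i+1}\Big),\qquad \xi(u^-)=\psi\Big(\sum\tr u^-_{i+1,i}\Big).
\]
We embed $D^\times$ diagonally and put $H=D^\times U$, $H^-=D^\times U^-$. The reduced norm of $M_n(D)$ is $\Nrd$.

In $\GL_{2n}$, let $N$ and $N^-$ be the upper and lower maximal unipotent subgroups, and put $\psi_N(u)=\psi(\sum u_{i+1,i})$ on $N^-$. Let $R\subset N^-$ be the unipotent radical of type $(2,\dots,2)$.

Additive measures are self-dual. Representations are smooth, and of Casselman--Wallach type at infinity. The symbol $\cS$ denotes Schwartz spaces. We often use the Dixmier--Malliavin theorem \cite{DM}: a smooth vector is a finite sum of convolutions of smooth vectors with test functions on any given closed subgroup.

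\subsection{The Weil representation}
Let $V$ be $D$ with the bilinear form $(x,y)=\tr(x\bar y)$, so that $(x,x)=2q(x)$. Call the standard basis of row vectors $e_1,e_1^*,\dots,e_n,e_n^*$, and make it a symplectic basis with $\langle e_i^*,e_j\rangle=\delta_{ij}$. The group $\Sp_{2n}$ acts on rows on the right, and on $\cS(V^n)$ by the Weil representation $\omega$. We need the following formulas.
\begin{itemize}
\item For $b$ symmetric, the element $n(b)\colon e_i\mapsto e_i,\ e_i^*\mapsto e_i^*+\sum b_{ij}e_j$ acts as multiplication by $\psi(\frac12\sum b_{ij}(x_i,x_j))$.
\item The element $e_i\mapsto z^{-1}e_i,\ e_i^*\mapsto ze_i^*$ sends $\phi(x)$ to $|z|^{2n}\phi(zx)$. Permutations of the $n$ planes permute the variables.
\item If $n=1$ and $D$ is split, the element $e\mapsto-e^*,\ e^*\mapsto e$ sends $\phi$ to $\hat\phi(x)=\int\phi(y)\psi((x,y))\,dy$.
\end{itemize}

\subsection{The Siegel--Weil formula}
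Let $n=3$. For $\phi\in\cS(V_\A^3)$, let $[\phi]\in I(\frac12)$ extend the function $g\mapsto\omega(g)\phi(0)$ on $\Sp_6(\A)$. These vectors generate $\Pi(D)$ under $\GSp_6(\A)$.

Let $h=(h_1,h_2)\in(D_\A^\times)^2$. Put $\nu=\nu(h)=q(h_2)/q(h_1)$ and $d_\nu=\diag(1,\nu,1,\nu,1,\nu)$. For $g\in\Sp_6(\A)d_\nu$ define
\[
\theta(g,h;\phi)=|\nu|^3\sum_{x\in V^3}\omega(d_\nu^{-1}g)\phi(h_1^{-1}xh_2).
\]
This is the theta kernel of \cite[\S3]{HK}, evaluated at $g$ and at the similitude $x\mapsto\nu h_1xh_2^{-1}$. It satisfies $\theta(zg,(h_1,zh_2);\phi)=\theta(g,h;\phi)$ for $z\in\A^\times$. For $\varphi\in\pi$ put
\[
\Theta(h;\varphi,\phi)=\int_{\Sp_6(F)\bs\Sp_6(\A)d_\nu}\varphi(g)\theta(g,h;\phi)\,dg.
\]

\begin{lem}\label{seesaw}
There is a constant $c>0$, depending only on $D$ and the measures, such that
\[
Z(\tfrac12,\varphi,[\phi])=c\int_{[PD^\times]^2}\Theta(h;\varphi,\phi)\chi(\nu(h))\,dh
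\]
whenever the integral over $h$ converges absolutely.
\end{lem}

\begin{proof}
The Siegel--Weil formula \cite{KR}, \cite[Theorem 4.2]{HK} says that $E(g,[\phi])$ is twice the integral of the theta kernel over $[\mathrm O(V)]$, regularized if $D$ is split. The determinant character of $\mathrm O(V_v)$ is not a quotient of $\cS(V_v^3)$, since $3<\dim V$ \cite{SZ}. So we may integrate over $[\SO(V)]$ instead. If $D$ is a division algebra, the lemma now follows from Fubini's theorem, as in \cite[Lemma 5.1]{HK}.

Let $D$ be split. At a finite place $v$ where everything is unramified, there is a Hecke operator $\alpha$ on $\SO(V_v)$ with $\int\alpha=1$ such that $\theta(g,h;\omega(\alpha)\phi)$ decreases rapidly in $h$, with moderate growth in $g$. Its integral is the regularized one \cite[\S1]{Ich}, \cite[\S3]{GQT}. Fubini's theorem therefore applies to $\omega(\alpha)\phi$. Replacing $\phi$ by $\omega(\alpha)\phi$ does not change $[\phi]$. It convolves $\Theta$ with $\alpha$, so it does not change the integral over $h$ either.
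\end{proof}

\section{The local zeta integrals and proof of Theorem \ref{local}}\label{sec:local}

In this section $k=F_v$, and we drop $v$. Since $\pi$ is generic and unitary, it is an irreducible product of representations $\delta_i|\det|^{r_i}$, where $\delta_i$ is a unitary discrete series of $\GL_{n_i}(k)$. Counted with multiplicities $n_i$, the exponents $r_i$ are
\[
\pm c_1,\ \pm c_2,\ \pm c_3,\qquad \tfrac12>c_1\ge c_2\ge c_3\ge0.
\]
For a set $I$ of indices, let $\sigma_I$ be the product of the corresponding factors. It is irreducible and generic. Let $\omega_I$ be its central character.

We conjugate $\GSp_6$ so that it is defined by an antidiagonal form. Let $N'$ be the unipotent radical of its standard parabolic subgroup with Levi factor $\GL_2\times\GL_2$, and let $w\in\Sp_6$ represent the reflection in the long simple root. The local integral of \cite{GR} (compare \cite[\S2.2]{Zha}) is
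\[
Z(s,W,\Phi)=\int_{k^\times N'\bs\GSp_6(k)}W(g)\chi(\nu(g))\Phi_s(wg)\,dg.
\]
Here $W$ is a Whittaker function of $\pi$ for a generic character of $N$ that is trivial on $N'$. Put
\[
t(a,b,y)=\diag(aby,by,y,1,b^{-1},(ab)^{-1}),\qquad z(y)=t(1,1,y).
\]
The simple roots of $G$ take the values $a,b,y,b,a$ on $t(a,b,y)$. We compare both $Z$ and the $L$-factor with
\[
M(s,W)=\int_{k^\times}W(z(y))\chi(y)|y|^{s-9/2}\,d^\times y.
\]

\subsection{Reduction to one variable}
Let $W^\natural(a,b,y)=|a|^{-5}|b|^{-8}|y|^{-9/2}W(t(a,b,y))$. The standard estimate for Whittaker functions in terms of exponents \cite{LM}, \cite[15.2]{Wal} reads
\begin{equation}\label{bound}
|W^\natural(a,b,y)|\ll_{\epsilon,A}\frac{|a|^{-2c_1-\epsilon}|b|^{-2c_1-2c_2-\epsilon}|y|^{-c_1-c_2-c_3-\epsilon}}{(1+|a|+|b|+|y|)^{A}},
\end{equation}
with a constant that is a continuous seminorm in $W$.

Let $\fn$ be the nilradical of the parabolic subalgebra of type $(3,3)$. If $k$ is non-archimedean, a nonzero polynomial in $z(\varpi)$ kills the corresponding Jacquet module. It maps any $W$ to a function that vanishes at $t(a,b,y)$ for $|y|$ small, uniformly in $a$ and $b$. If $k$ is archimedean, then for each $j$ some nonzero polynomial in the generator of $z$ lies in $\fn^jU(\mathfrak g)$ modulo the annihilator of $\pi$. An element of $\fn$ multiplies $W(t(a,b,y))$ by a linear form in $y$ and $\bar y$.

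In both cases we obtain a nonzero entire function $Q(s)$, independent of $W$, with the following property. The function
\begin{equation}\label{inner}
Q(s)\int W^\natural(a,b,y)\chi(y)|y|^s\,d^\times y
\end{equation}
is holomorphic for $\Rel s>0$, and satisfies the bound \eqref{bound} in $a$ and $b$, locally uniformly in $s$. In particular $M(s,W)$ is meromorphic there. Let $m\ge0$ be the largest order of its pole at $\frac12$, as $W$ varies. Then $(s-\frac12)^mM(s,W)$ is nonzero at $\frac12$ for some $W$. When $m=0$ this holds because $W(z(y))$ can be any element of $C_c^\infty(k^\times)$.

\begin{lem}\label{ZM}
The function $(s-\frac12)^mZ(s,W,\Phi)$ is holomorphic at $s=\frac12$. Its value there is continuous in the data and not identically zero.
\end{lem}

\begin{proof}
Let $x(u)$ be the root subgroup of the long simple root, and $K$ a maximal compact subgroup of $\GSp_6(k)$. For $\Rel s$ large, the Iwasawa decomposition gives
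\[
Z(s,W,\Phi)=\int_K\chi(\nu(\kappa))\int(\pi(\kappa)W)^\natural(a,b,y)\,\chi(y)|a|^{2s}|b|^{4s}|y|^s\,\Gamma_{s,\kappa}(y)\,d^\times a\,d^\times b\,d^\times y\,d\kappa,
\]
where $\Gamma_{s,\kappa}$ is the Fourier transform of $u\mapsto\Phi_s(wx(u)\kappa)$. The latter function is $O((1+|u|)^{-2\Rel s-1})$. Hence for $\Rel s>\frac12-\epsilon$ we have
\[
\Gamma_{s,\kappa}(y)=(\text{a polynomial})+O(|y|^{1-3\epsilon}).
\]
The polynomial is constant unless $k=\C$, when it has degree at most one in $y,\bar y$.

Since $2c_1<1$, $2c_1+2c_2<2$ and $c_1+c_2+c_3<\frac32$, the error term contributes an absolutely convergent integral, by \eqref{bound}. The polynomial can be absorbed into $\pi(\kappa)W$ by the action of $\fn$. The integral over $y$ is then the one in \eqref{inner}. Up to a factor independent of $s$ it is $M(s,\cdot)$ of a translate, so its pole has order at most $m$. Apply the maximum principle on a small circle around $\frac12$ on which $Q\neq0$. It shows that the bound for \eqref{inner} persists near $\frac12$ with $Q(s)$ replaced by $(s-\frac12)^m$. So the integrals over $a$ and $b$ converge, which proves holomorphy and continuity.

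For the nonvanishing we show that each $M(s,W)$ is a finite sum of integrals $Z(s,W_s,\Phi)$, with $W_s$ entire in $s$. Let $P'=w^{-1}Pw$. Take sections whose support is compact in the open cell around $P'$, and apply \cite{DM}. We obtain the integral of an arbitrary $W$ over $k^\times N'\bs P'$, against a character depending on $s$. This is an integral over the torus $t(a,b,y)$ and four negative root subgroups of $\GSp_6$. We name their parameters after the matrix entries that they occupy:
\[
x\colon(4,3);\qquad u_1\colon(2,1),(6,5);\qquad u_2\colon(4,1),(6,3);\qquad u_3\colon(4,2),(5,3).
\]

We remove variables in three steps. In each, we convolve $W$ with a Schwartz function on an abelian unipotent subgroup of $G$. This multiplies the integrand by an arbitrary Schwartz function of certain variables, which are coordinates on a subgroup. We move that subgroup to the right and apply \cite{DM} to it. The power of $|b|$ or $|a|$ is absorbed into the test function, which is where $W_s$ acquires its dependence on $s$.
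\begin{enumerate}
\item Use the group $X$ with entries $(i,j)$, $i\in\{1,2,4\}$, $j\in\{3,5,6\}$. After integration over $x$, the integrand transforms on the left under $X$ by a character of the entries $(2,3)$ and $(4,5)$. This is a nontrivial character of the three-dimensional group $X/(X\cap\GSp_6)$. Its orbit under $P'$ is open, and $(b,u_1,u_2)$ are coordinates on a dense open part of the orbit. So we can remove $b,u_1,u_2$.
\item Use the entries $(1,2)$ and $(1,4)$, with parameters $v,v'$. They multiply the remaining integrand by $\psi(\pm a(v-u_3v'))$. So we can remove $a,u_3$.
\item Use the entry $(2,4)$, with parameter $v$. It multiplies the remaining integrand by $\psi(\pm xv)$. So we can remove $x$.
\end{enumerate}
What is left is $M(s,W)$.
\end{proof}

\subsection{The pole of the $L$-factor}
Let $\ell$ be the order of the pole of $L(s,\pi,\La^3\otimes\chi)$ at $\frac12$. By multiplicativity \cite{Sha}, this $L$-factor is the product of the factors
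\[
L\Big(s+\sum m_ir_i,\ \textstyle\bigotimes_i\La^{m_i}\delta_i\otimes\chi\Big),\qquad 0\le m_i\le n_i,\quad\sum m_i=3.
\]
Each is holomorphic where its first argument has positive real part \cite{HO}. A sum of three of the six exponents that is at most $-\frac12$ must be $-c_1-c_2\pm c_3$. This leaves three cases.
\begin{enumerate}
\item[(a)] $c_2=0$. Then $\ell=0$.
\item[(b)] $c_2=c_3>0$. Let $\sigma$ be the product of the factors with $r_i<0$, a representation of $\GL_3$. Then $\ell$ is the order of the pole of $L(s,\omega_\sigma\chi)$.
\item[(c)] $c_2>c_3$. Let $\tau$ be the product of the factors with $r_i\le-c_2$, let $\sigma_0$ be the product of those with $|r_i|<c_2$, and let $\sigma=\tau\times\sigma_0$, a representation of $\GL_4$. Then $\ell$ is the order of the pole of the standard factor $L(s,\sigma^\vee\otimes\omega_\sigma\chi)$, and also of $L(s,\sigma_0\otimes\omega_\tau\chi)$.
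\end{enumerate}
In case (c) there is no pole if $\sigma_0$ is a discrete series, because $c_1+c_2<1$. Thus in all cases
\begin{equation}\label{ell}
\ell=\#\Big\{I:\ \sum_{i\in I}n_i=3,\ L(s,\omega_I\chi)\text{ has a pole at }s=\tfrac12\Big\}.
\end{equation}
The same computation applies to the factors defined by the local Langlands correspondence.

By Lemma \ref{ZM}, the next lemma completes the proof of Theorem \ref{local}.

\begin{lem}
We have $m=\ell$.
\end{lem}

\begin{proof}
We first show $m\ge\ell$. Let $\sigma$, on $\GL_r$, be as in (b) or (c). For any Whittaker function $W_\sigma$ of $\sigma$ and any $\phi\in\cS(k^r)$, there is a $W$ with
\[
W(\diag(g,1))=W_\sigma(g)\,\phi((0,\dots,0,1)g)\,|\det g|^{(6-r)/2}.
\]
Indeed, one takes the Jacquet integral of a section that is a Schwartz function on the open cell \cite[(9.1)]{JPSS}, \cite{J3}. If $r=3$, then $M(s,W)$ is an arbitrary Tate integral for $\omega_\sigma\chi$. If $r=4$, then
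\[
W_\sigma(\diag(y,y,y,1))=\omega_\sigma(y)\widetilde W(\diag(y,1,1,1)),
\]
with $\widetilde W$ an arbitrary Whittaker function of $\sigma^\vee$. So $M(s,W)$ is an arbitrary $\GL_4\times\GL_1$ integral for $\sigma^\vee\otimes\omega_\sigma\chi$. These integrals realize the $L$-factor \cite{JPSS,J3}, whence $m\ge\ell$.

We now show $m\le\ell$. Let $J$ be the normalized Jacquet module of $\pi$ along $\fn$. For archimedean $k$ we mean the sum of the generalized $z$-eigenspaces in $\varprojlim\pi/\fn^j\pi$, formed with the Harish-Chandra module. By the discussion before \eqref{inner}, the coefficients of the polar part of $M(s,\cdot)$ at $\frac12$ are linear forms on $J$. Put $\eta=\chi^{-1}|\cdot|^{-1/2}$. The identity
\[
M(s,\pi(z(y))W)=\chi(y)^{-1}|y|^{9/2-s}M(s,W)
\]
shows that $z(k^\times)$ has a Jordan block of size at least $m$ on the generalized eigenspace $J_\eta$. In particular $m$ is at most the length of $J_\eta$ under $\GL_3\times\GL_3$.

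The class of $J$ in the Grothendieck group is
\begin{equation}\label{geom}
\Big(\sum_I\sigma_I\boxtimes\sigma_{I^c}+\text{terms in which some }\delta_i\text{ is divided between the two blocks}\Big)\otimes\Sigma.
\end{equation}
For non-archimedean $k$ we have $\Sigma=\C$, and this is the geometric lemma \cite{BZ2}. For archimedean $k$ we have $\Sigma=\operatorname{Sym}(\fn_\C)$. In that case \eqref{geom} follows from the formula for induced characters and the theorem of Hecht and Schmid \cite[\S3]{HS}, which identifies the character of $J$, up to normalization, with that of $\pi$ on the elements contracting $\fn$.

On a term where some $\delta_i$ is divided, the real exponent of $z$ is at least $\frac12+\sum m_ir_i$. Here $\sum m_ir_i>-1$. Otherwise the three exponents used would be all the negative ones, and no $\delta_i$ would be divided. So these terms do not contribute to $J_\eta$.

A term $\sigma_I\boxtimes\sigma_{I^c}$ contributes exactly when $\eta\omega_I^{-1}$ is a weight of $z$ on $\Sigma$, that is, when $L(s,\omega_I\chi)$ has a pole at $\frac12$. If only the trivial weight occurs, then $J_\eta$ has length $\ell$ by \eqref{ell}, and we are done.

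Since $c_1+c_2+c_3<\frac32$, a nontrivial weight can occur only in the following situation: $k=\C$, $c_1+c_2+c_3=1$, the set $I$ indexes the negative exponents, and the weight is $y$ or $\bar y$. Say it is $y$. Then $J_{\omega_I}$ is irreducible, so $z$ acts by scalars on $(\fn J)_\eta$, which is a quotient of $\fn^{1,0}\otimes J_{\omega_I}$. It suffices to show that $(J/\fn J)_\eta$ has no constituent in common with $\fn^{1,0}\otimes J_{\omega_I}$, for then its length is at most $\ell-1$.

Let $\lambda=(\lambda_i)$ be the holomorphic infinitesimal character of $\pi$. By the Casselman--Osborne lemma, a common constituent would make $\lambda+\alpha$ a permutation of $\lambda$ for some root $\alpha$ of $\fn$. This forces $\lambda_j-\lambda_i=1$ for some $i\in I$ and $j\notin I$. If $i$ and $j$ index the two halves of one complementary series, then $\lambda_j-\lambda_i=2c_a<1$ for some $a$. Otherwise we get $c_a+c_b\in\frac12\mathbb Z$ for some $a\ne b$, whereas $\frac12<c_a+c_b<1$. Both are impossible.
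\end{proof}

\section{Orbital integrals}\label{sec:orbital}

\subsection{Matching}
Let $k=F_v$. For $x=(x_1,\dots,x_n)\in(D^\times)^n$, viewed also as a diagonal matrix, put $t(x)=\diag(1,q(x_1),\dots,1,q(x_n))$. For functions $f$ on $\GL_n(D)$ and $f'$ on $\GL_{2n}(k)$, and for $\phi\in\cS(V^n)$, define
\begin{align*}
O(x,f)&=\int_{U^-\times U}f(u^-xu)\xi(u^-)\xi(u)\,du^-du,\\
O'(x,f'\otimes\phi)&=\int_R\int_{\Sp_{2n}}f'(rt(x)g)\psi_N(r)\,\omega(g)\phi(x)\,dg\,dr.
\end{align*}
We say that $f$ \emph{matches} $f'\otimes\phi$, or a finite sum of such tensors, if for all $x$
\[
O(x,f)=|q(x_1\cdots x_n)|\,O'(x,f'\otimes\phi).
\]

Let $n=3$ and $T_0=\{\diag(1,*,1,*,1,*)\}$. The sets $G^\reg=RT_0\Sp_6$ and $G_D^\reg=U^-(D^\times)^3U$ are Zariski open, and both decompositions are unique. The first set is defined by the nonvanishing of the Pfaffians of the Gram matrices of the first two rows and of the first four rows. The second is defined by $\Delta_1\Delta_2\ne0$, where $\Delta_j$ is the reduced norm of the upper left $j\times j$ block. Call $f'$ \emph{regular} if it lies in $C_c^\infty(G^\reg(k))$. Call $f\in\cS(G_D(k))$ \emph{regular} if its support lies in $G_D^\reg(k)$.

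\begin{lem}\label{transfer}
If $f'$ is regular, then $f'\otimes\phi$ matches a regular $f$. Every $f\in C_c^\infty(G_D^\reg(k))$ matches a finite sum of tensors $f'\otimes\phi$ with $f'$ regular.
\end{lem}

\begin{proof}
The function $O'$ is a Schwartz function on $V^3$, on whose support the $q(x_i)$ stay in a compact subset of $k^\times$. Take $f(u^-xu)=a(u^-,u)|q(x_1x_2x_3)|O'(x)$ with a suitable test function $a$. Conversely, if $f'(rtg)=a(r)b(t)\beta(g)$, then $O'(x)$ is a constant times $b(t(x))\,\omega(\beta)\phi(x)$. By \cite{DM}, sums of such functions include all of $C_c^\infty((D^\times)^3)$.
\end{proof}

\subsection{The inversion formula}
For the rest of this section $k$ is non-archimedean, with ring of integers $\fo$ and residue field of cardinality $p\ge7$. We assume that $\psi$ is unramified, that $D=M_2(k)$, and that $\Sp_{2n}(\fo)$ has volume one.

Let $\mathcal B_n=\cS(M_n(D))$. Let $\mathcal A_n$ be the space of $\Sp_{2n}$-coinvariants of $\cS(M_{2n}(k))\otimes\cS(V^n)$, for the action $g(f'\otimes\phi)=f'(\cdot\,g)\otimes\omega(g)\phi$. For $x\in D^\times$ we define maps $d_x\colon\mathcal B_n\to\mathcal B_{n-1}$ and $d_x\colon\mathcal A_n\to\mathcal A_{n-1}$ by
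\begin{align*}
d_xf(X)&=|q(x)|^{2n-2}\iint f(u^-\diag(x,X)u)\xi(u^-)\xi(u)\,du^-du,\\
d_x(f'\otimes\phi)&=|q(x)|^{2n-1}\int_{\Sp_{2n-2}\bs\Sp_{2n}}\Big(X\mapsto\int f'(r\diag(1,q(x),X)g)\psi_N(r)\,dr\Big)\otimes\omega(g)\phi(x,\cdot)\,dg.
\end{align*}
Here $u^-$ and $u$ run over the unipotent radicals of type $(1,n-1)$, and $r$ over the lower one of type $(2,2n-2)$. All integrands are compactly supported. For $\zeta$ in either space, put $\Omega(\zeta)(x)=d_{x_n}\cdots d_{x_1}\zeta$. Then
\[
\Omega(f)=\prod|q(x_i)|^{2(n-i)}\,O(x,f),\qquad\Omega(f'\otimes\phi)=\prod|q(x_i)|^{2(n-i)+1}\,O'(x,f'\otimes\phi).
\]
So matching means equality of the functions $\Omega$.

On $\mathcal B_n$, put $\hat f(Y)=\int f(X)\psi(-\tr XY)\,dX$ and $\cF f(Y)=\hat f(Y^\dagger)$, where
\[
Y^\dagger_{ij}=(-1)^{i+j}\,\overline{Y_{n+1-j,\,n+1-i}}.
\]
The map $\dagger$ reverses products, preserves $U$ and $U^-$, and inverts $\xi$. On $\mathcal A_n$, view $f'$ as a function of the rows $w_1,\dots,w_{2n}$, and put $\cF(f'\otimes\phi)=\cF f'\otimes\phi$, with
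\[
\cF f'(w')=\int f'(w)\,\psi\Big(\sum_j(-1)^{j-1}\langle w_j,w'_{2n+1-j}\rangle\Big)dw.
\]
Finally, let $\kappa(x,y)=(x,y)/(q(x)q(y))$.

\begin{prop}\label{inversion}
Let $\zeta$ lie in $\mathcal A_n$ or $\mathcal B_n$. As a function of its last variable, $\Omega(\zeta)$ extends to an element of $\cS(V)$. For $x,y_1,\dots,y_{n-1}\in D^\times$,
\[
\int_V\Omega(\cF\zeta)(y_1,\dots,y_{n-1},y)\,\psi((x,y))\,dy=\psi(\kappa(x,y_{n-1}))\;\Omega(\cF d_x\zeta)(y_1,\dots,y_{n-1}).
\]
The factor $\psi(\kappa)$ is omitted when $n=1$.
\end{prop}

\begin{proof}
The first assertion reduces to $n=1$, where it is visible in the formulas below.

\emph{The space $\mathcal B_n$} (compare \cite{J1}). For $n=1$ this is Fourier inversion. For $n>1$, use blocks of sizes $1$ and $n-1$. Let $\varepsilon'=(1,0,\dots,0)$, and let $\varepsilon$ be its transpose. We claim that for $E\in\GL_{n-1}(D)$,
\begin{multline*}
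|\Nrd E|^{-2}\int\hat f\mm{Y}{B'}{C'}{E}\,\psi\big(\tr(x(Y-B'E^{-1}C')-B'E^{-1}\varepsilon-\varepsilon'E^{-1}C')\big)\,dY\,dB'\,dC'\\
=\psi(\tr(\varepsilon'E^{-1}\varepsilon x^{-1}))\,\widehat{d_xf}(E).
\end{multline*}
Insert the definition of $\hat f$ as an integral of $f\mm ABCX$. Integration over $Y$ imposes $A=x$. Integration over $C'$ imposes $B'=-x^{-1}(BE+\varepsilon')$, with Jacobian $|q(x)|^{2-2n}|\Nrd E|^2$. The remaining phase is
\[
\tr\big((C+E^{-1}\varepsilon)x^{-1}(BE+\varepsilon')-XE\big),
\]
and expanding it gives the claim. Now put $E=(u^-\diag(y_1,\dots,y_{n-1})u)^\dagger$, so that $\varepsilon'E^{-1}\varepsilon=\bar y_{n-1}^{-1}$, and integrate against $\xi(u^-)\xi(u)$.

\emph{The space $\mathcal A_1$.} Put $f^\flat(w_1,w_1')=\int f'(w_1,w_2)\psi(-\langle w_2,w_1'\rangle)\,dw_2$. By Fourier inversion on a line,
\[
\int f'(e,ce^*+te)\psi(t)\,dt=\int f^\flat(e,e^*+te)\psi(tc)\,dt.
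\]
Taking $c=q(x)$ and using the formula for $\omega(n(t))$, we find
\[
\Omega(f'\otimes\phi)=\int_{\SL_2}f^\flat(eg,e^*g)\,\omega(g)\phi\,dg\in\cS(V).
\]
Also $(\cF f')^\flat(a,b)=f^\flat(-b,a)$. Translating $g$ by the Weyl element gives the proposition for $n=1$.

\emph{The space $\mathcal A_n$, $n>1$.} Let $\tilde f_g(w_1,w_2;w'_1,\dots,w'_{2n-2})$ be the partial Fourier transform of $f'(\cdot\,g)$ in $w_3,\dots,w_{2n}$, with the kernel of $\cF$. After permuting planes, we can use on both sides one plane $\langle e,e^*\rangle$ for the variable $x$, and its orthogonal complement $\mathbb W'$ for $y=(y_1,\dots,y_{n-1})$. Let $\langle e',e'^*\rangle$ be the plane of $y_{n-1}$. Put $c=q(x)$ and $c'=q(y_{n-1})$. For $r$ in the group $R$ of $\GL_{2n-2}$, let $w'_1,\dots,w'_{2n-2}\in\mathbb W'$ be the rows of $rt(y)$. They are orthogonal to $e'$, except that $\langle w'_{2n-2},e'\rangle=c'$.

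We claim that the left side of the proposition and $\Omega(\cF d_x\zeta)(y)$ both have the form
\[
|c|\prod_{i<n}|q(y_i)|^{2(n-i)-1}\iint\tilde f_g(\mathbf w)\,\psi_N(r)\,\omega(g)\phi(x,y)\,dr\,dg,
\]
with $\mathbf w$ equal respectively to
\[
\mathbf w_1=(e,\ ce^*-e'/c';\ w'_1,\dots,w'_{2n-2}),\qquad\mathbf w_2=(e,\ ce^*;\ w'_1,\dots,w'_{2n-3},\ w'_{2n-2}+e/c).
\]
For $\mathbf w_2$: the integral over $r$ in $d_x$ runs over the components $z_j\in\langle e,e^*\rangle$ of $w_3,\dots,w_{2n}$. It carries the character $\psi(\langle z_3,e\rangle/c)$ and the Jacobian $|c|^{2-2n}$. For $\mathbf w_1$: in $d_{y_{n-1}}\cdots d_{y_1}\cF\zeta$ we integrate over the components $z,z'\in\mathbb W'$ of $w'_{2n-1},w'_{2n}$. The character is $\psi(\langle z,e'\rangle/c')$ and the Jacobian is $\prod|q(y_i)|^{-2}$. The result is the rank one transform $\cF$ of the function $\tilde f_g(w_1,w_2-e'/c';w')$ of $w_1,w_2\in\langle e,e^*\rangle$. The case $n=1$ then gives the claim.

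Let $\tau$ be the element $n(b)$ with $e^*\mapsto e^*+e'/(cc')$ and $e'^*\mapsto e'^*+e/(cc')$. Then $\mathbf w_2=\mathbf w_1\tau$, and $\omega(\tau)$ is multiplication by $\psi(\kappa(x,y_{n-1}))$. The substitution $g\mapsto\tau^{-1}g$ finishes the proof.
\end{proof}

Given an element of $\mathcal A_n$ and an element of $\mathcal B_n$, let $\delta_j(x_1,\dots,x_j;y_1,\dots,y_{n-j})$ be the difference of the two values of $\Omega(\cF d_{x_j}\cdots d_{x_1}\zeta)(y)$. For $j\ge1$ and $l=n-j$, the proposition gives
\begin{equation}\label{chain}
\psi(\kappa(x_j,y_l))\,\delta_j(x_1,\dots,x_j;y_1,\dots,y_l)=\int_V\delta_{j-1}(x_1,\dots,x_{j-1};y_1,\dots,y_l,y)\,\psi((x_j,y))\,dy.
\end{equation}
In particular $\delta_n=0$ if and only if $\delta_0=0$. Thus $\cF$ preserves matching.

\subsection{The fundamental lemma}

\begin{lem}\label{uncertainty}
Let $\alpha,\beta\in|k^\times|$. Let $0\ne h\in\cS(V)$ be supported in $|q|\le\alpha$, with $\hat h$ supported in $|q|\le\beta$. Then $\alpha\beta\ge1$. If $\alpha\beta=1$, then $h$ is invariant under scaling by $\fo^\times$, and for each $z\in V$ with $|q(z)|>\beta$ there is a $y$ with
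\[
h(y)\neq0,\qquad|q(y)|=\alpha,\qquad(y,z)\notin\fo.
\]
\end{lem}

\begin{proof}
The matrix coefficients of $\SL_2(k)$ on $\cS(V)$ are $O(|a|^{-2})$ at $\diag(a,a^{-1})$, $|a|\geq1$. So they vanish at infinity and are square integrable. The vector $h$ is fixed by the elements of the two root subgroups whose parameters have size at most $\alpha^{-1}$ and $\beta^{-1}$ respectively. If $\alpha\beta<1$ these generate an unbounded group, which is impossible.

If $\alpha\beta=1$, a similitude reduces us to $\alpha=\beta=1$. Then $h$ is fixed by $\SL_2(\fo)$, hence by scaling. Let $h_0$ be the restriction of $h$ to $|q|=1$. The number $\|h-h_0\|^2$ is the average of $\langle\omega(n(t))h,h\rangle$ over $t\in\varpi^{-1}\fo$. By \cite{CHH}, for $|t|=p$ this coefficient is at most $\Xi(n(t))\|h\|^2\le3p^{-1}\|h\|^2$, where $\Xi$ is Harish-Chandra's function. Therefore
\[
\|h_0\|^2\ge(1-4/p)\|h\|^2.
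\]
Suppose that $(y,z)\in\fo$ on the support of $h_0$. Then $\hat h_0$ is invariant under translation by $\fo z$. Since $|q(z)|>1$, for each $v\in V$ the $t\in\fo$ with $|q(v+tz)|\le1$ lie in at most two residue classes. Hence
\[
\|h_0\|^2=\langle\hat h_0,\hat h\rangle\le(2/p)^{1/2}\|h_0\|\,\|h\|.
\]
The two inequalities are incompatible for $p\ge7$.
\end{proof}

Let $\phi_0$ be the characteristic function of $M_2(\fo)^n$.

\begin{prop}\label{unit}
The characteristic function $f_0$ of $M_{2n}(\fo)$ matches $f_0\otimes\phi_0$.
\end{prop}

\begin{proof}
Both elements are fixed by $\cF$, so $\delta_0$ and $\delta_n$ are the same function $\delta$. Minors and Pfaffians of integral matrices are integral. So $\delta(x)\ne0$ implies $|q(x_1\cdots x_j)|\le1$ for all $j$. If $|q(x)|=1$, then on each side $d_x$ sends our element to $\mathbf 1_{M_2(\fo)}(x)$ times the corresponding element for $n-1$. By induction, $\delta(x)=0$ when $|q(x_1)|=1$.

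Suppose $\delta\ne0$. Let $(\alpha_1,\dots,\alpha_n)$ be the lexicographically largest value of $(|q(x_i)|)_i$ at the points where $\delta\ne0$, and let $x^0$ attain it. Then $\alpha_1<1$. Put $\beta_i=\alpha_{n+1-i}^{-1}$.

Consider a point with $\delta_j(x;y)\ne0$ and $|q(x_i)|=\alpha_i$ for $i<j$. By \eqref{chain}, the function $\delta(x_1,\dots,x_j,\cdot)$ is nonzero, so
\begin{equation}\label{xmax}
|q(x_j)|\le\alpha_j.
\end{equation}
By \eqref{chain} and Lemma \ref{uncertainty}, we can drop $x_j$ and append a $y_{n-j+1}$ with $|q(y_{n-j+1})|\ge\beta_{n-j+1}$, so that $\delta_{j-1}\neq0$ at the new point. We continue down to $\delta_0$, where $\prod|q(y_i)|\le1$. Since also $\prod\alpha_i\le1$, we conclude:
\begin{equation}\label{ymax}
\text{if }|q(y_i)|\ge\beta_i\text{ for all }i\le n-j,\text{ then these are equalities.}
\end{equation}
Starting from $x^0$, the same process shows that $\prod\alpha_i=1$. It produces $y^0$ with $|q(y_i^0)|=\beta_i$ and $\delta_j(x^0_{\le j};y^0_{\le n-j})\ne0$ for every $j$.

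Fix $1\le j<n$, put $l=n-j$, and let $E(x,y)=\delta_j(x^0_{<j},x;y^0_{<l},y)$. By \eqref{chain}, \eqref{xmax} and \eqref{ymax}, the equality case of Lemma \ref{uncertainty} applies to each of the following functions, whenever it is nonzero:
\begin{itemize}
\item $E(x,\cdot)$ for $|q(x)|=\alpha_j$, with the bounds $\beta_l$ and $\alpha_{j+1}$;
\item $\psi(\kappa(\cdot,y))E(\cdot,y)$ for $|q(y)|=\beta_l$, with the bounds $\alpha_j$ and $\beta_{l+1}$.
\end{itemize}
Let $|q(x)|=\alpha_j$, $|q(y)|=\beta_l$ and $E(x,y)\ne0$. The two invariances under scaling give
\[
\psi\big((1-u)(1-u')\kappa(x,y)\big)=1\qquad\text{for all }u,u'\in\fo^\times.
\]
Hence $\kappa(x,y)\in\fo$. Apply the last assertion of the lemma to $E(x_j^0,\cdot)$ and $z=x_j^0/(q(x^0_j)q(y^0_l))$. It gives $\alpha_j^{-1}\beta_l^{-2}\le\beta_l^{-1}$, that is, $\alpha_j\ge\alpha_{j+1}$.

Thus $1>\alpha_1\ge\dots\ge\alpha_n$, which contradicts $\prod\alpha_i=1$.
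\end{proof}

\begin{prop}\label{hecke}
Every $T$ in the spherical Hecke algebra $\cH$ of $\GL_6(k)$ matches $T\otimes\phi_0$.
\end{prop}

\begin{proof}
Identify $T$ with the Satake transform $P(a)$ of $T|\det|^3$, where $a=(a_1,\dots,a_6)$. Let $\cH'$ be the subspace of $\cH$ on which the proposition holds. The orbital integrals at $x$ only involve matrices with $|\det|=|q(x_1x_2x_3)|$. So a bi-invariant $f\in\cS(M_6(k))$ matches $f\otimes\phi_0$ if and only if all its homogeneous components lie in $\cH'$. By Proposition \ref{unit}, $1\in\cH'$. Replacing $f$ by $f(z\,\cdot)$ replaces $\Omega(x)$ by $|z|^{-12}\Omega(zx)$ on both sides. So $\cH'$ is stable under multiplication by $(a_1\cdots a_6)^{\pm1}$.

On bi-invariant functions both transforms $\cF$ are the usual Fourier transform. By the functional equation of \cite{GJ}, it sends $P(a)$ to the series
\[
P(a^{-1})\prod_i\frac{1-p^{-1/2}a_i^{-1}}{1-p^{-1/2}a_i}.
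\]
Let $\gamma_j$ be the component of degree $j$ of $\gamma=\prod(1-p^{1/2}a_i)/(1-p^{-1/2}a_i)$. Since $\cF$ preserves matching, $P\in\cH'$ implies $P(a^{-1})\gamma_j\in\cH'$. Taking $j=0$ first, we see that $\cH'$ is stable under multiplication by every $\gamma_j$. The components of $\log\gamma$ are nonzero multiples of the power sums. So the $\gamma_j$ generate the symmetric polynomials, and $\cH'=\cH$.
\end{proof}

\section{Computation of the periods and proof of Theorem \ref{global}}\label{sec:global}

\subsection{The spectral identity}
Let $S$ be a finite set of places. We require it to contain the archimedean places, those with residue field of cardinality less than $7$, and those where $\pi$, $\chi$, $\psi$ or $D$ ramifies. Let $K^S$ be the standard maximal compact subgroup outside $S$, and $\cH^S$ its Hecke algebra. Outside $S$, our test functions $f'$ and $f$ are the unit of $\cH^S$, and $\phi$ is $\phi_0$. Put
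\[
K_f(x,y)=\int_{F^\times\bs\A^\times}\sum_{\gamma\in G_D(F)}f(x^{-1}\gamma zy)\,\omega_\pi(z)^{-1}dz,\qquad K_{f,\pi}(x,y)=\sum_\varphi\overline{\varphi(x)}\,\pi_D(f^\vee)\varphi(y).
\]
Here $f^\vee(g)=f(g^{-1})$, and $\varphi$ runs over an orthonormal basis of $\pi_D$. The sum is zero if $\pi_D$ does not exist. Define $K_{f'}$ and $K_{f',\pi}$ on $G$ in the same way. With $w_0\in G_D(F)$ the antidiagonal permutation matrix, set
\[
\varphi_{f'}(y)=\int_{[N^-]}K_{f',\pi}(n,y)\psi_N(n)^{-1}dn,\qquad J(f)=\sum_\varphi\cP_D(\pi_D(f^\vee)\varphi)\,\overline{\cP_D(\pi_D(w_0)\varphi)}.
\]
Thus $\varphi_{f'}\in\pi$.

\begin{prop}\label{identity}
Suppose that for each $v\in S$ the functions $f_v$ and $f'_v$ are regular, and that $f_v$ matches $f'_v\otimes\phi_v$. Then
\[
Z(\tfrac12,\varphi_{f'},[\phi])=c\,J(f),
\]
with $c$ as in Lemma \ref{seesaw}. The same holds for finite sums of tensors $f'\otimes\phi$.
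\end{prop}

The proof occupies the next two subsections. It is linear in $f'\otimes\phi$, so we write it for one tensor.

\subsection{The geometric sides}
Fix $h\in(D_\A^\times)^2$ and let $\nu=\nu(h)$. Put
\begin{align*}
\Psi_{f'}(x)&=\int_{\Sp_6(F)\bs\Sp_6(\A)d_\nu}K_{f'}(x,g)\,\theta(g,h;\phi)\,dg,\\
A(f')&=\int_{[N^-]}\Psi_{f'}(n)\psi_N(n)^{-1}dn,\\
B(f)&=\int_{[U^-]\times[U]}K_f(u^-h_1,uh_2)\,\xi(u^-)^{-1}\xi(u)\,du^-du.
\end{align*}
The first integral has compact support for each $x$, and $\Psi_{f'}$ has uniform moderate growth on $[G]$.

\begin{lem}\label{geometric}
For all $T\in\cH^S$ we have $A(T*f')=B(T*f)$.
\end{lem}

\begin{proof}
By Proposition \ref{hecke}, the functions $T*f$ and $(T*f')\otimes\phi$ match at every place. We rename them $f$ and $f'\otimes\phi$. We may omit the integral over $z$ from both kernels, since it is recovered by replacing $h_2$ with $zh_2$. Only regular rational points contribute. So $B$ unfolds to
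\[
\sum_{x\in(D^\times)^3}O(h_1^{-1}xh_2,f).
\]
The set $G^\reg(F)$ is the disjoint union of the sets $R(F)\,t\,\Sp_6(F)$, with $t=\diag(1,t_1,1,t_2,1,t_3)$. Unfold $R$ and $\Sp_6$. The three remaining root subgroups of $N^-$ are conjugated by $t$ into the $n(b)$ with $b$ diagonal. Integration over them selects the terms of $\theta$ with $q(x_i)=t_i$. As $t(x)d_\nu=t(h_1^{-1}xh_2)$, we find that $A$ unfolds to
\[
|\nu|^3\sum_{x\in(D^\times)^3}O'(h_1^{-1}xh_2,f'\otimes\phi).
\]
The two sums agree term by term, because $|q(h_1^{-1}x_ih_2)|=|\nu|$.
\end{proof}

\subsection{Isolating $\pi$}
Let $A_\pi$ and $B_\pi$ be defined like $A$ and $B$, with the kernels $K_{f',\pi}$ and $K_{f,\pi}$.

\begin{lem}\label{isolate}
We have $A_\pi(f')=B_\pi(f)$.
\end{lem}

\begin{proof}
Let $\lambda=(\lambda_v)_{v\notin S}$ run over the families of partitions with at most five parts, almost all empty. Let $T_\lambda\in\cH^S$ have the Schur polynomials $s_{\lambda_v}$ as Satake transforms. Let $s_\lambda(\pi)$ be its eigenvalue on $\pi$, and let $\|\lambda\|=\prod p_v^{|\lambda_v|}$. By Lemma \ref{geometric}, for $\Rel s$ large,
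\[
\mathcal D(s):=\sum_\lambda s_\lambda(\pi)\|\lambda\|^{-s}A(T_\lambda*f')=\sum_\lambda s_\lambda(\pi)\|\lambda\|^{-s}B(T_\lambda*f).
\]
If $\tau$ has central character $\omega_\pi^{-1}$, Cauchy's identity gives
\[
\sum_\lambda s_\lambda(\pi)s_\lambda(\tau)\|\lambda\|^{-s}=L^S(s,\pi\times\tau)/\zeta^S(6s).
\]
Let $\rho\ne0$ be the residue of this function at $s=1$ for $\tau=\pi^\vee$. We continue $\mathcal D$ to $\Rel s>1$ and compute the limit of $(s-1)\mathcal D(s)$ at $1$ in two ways.

\emph{The side of $G$.} The number $A(T*f')$ is the Whittaker coefficient at $1$ of the right convolution of $\Psi_{f'}$ by $T$. Conjugating by the long Weyl element, we may use $N$ in place of $N^-$. The projection of $\Psi_{f'}$ to $\pi^\vee$ contributes $\rho A_\pi(f')$ to the limit. We show that the remainder $\Psi$ contributes zero.

Let $P_1$ be the mirabolic subgroup and $F_S=\prod_{v\in S}F_v$. Applying \cite{DM} to $f'$, we may assume that $\Psi$ is the convolution of a function $\Psi'$ of the same kind with some $\alpha\in C_c^\infty(P_1(F_S))$. Let $\alpha^N$ be the integral of $\alpha$ over $N(F_S)$ against the generic character. The Kirillov model of $\pi_S$ contains all smooth equivariant functions on $P_1(F_S)$ that have compact support modulo $N$ \cite{BZ1,J4}. So there is an entire family $\varphi_s\in\pi$, unramified outside $S$, whose Whittaker function restricts to $\alpha^N|\det|^{1-s}$ on $P_1(F_S)$.

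Insert the Fourier expansion of $\varphi_s$, and use Shintani's formula outside $S$. That formula holds for any $K^S$-invariant Whittaker function, with $s_\lambda$ replaced by the operator $T_\lambda$. We find that, for $\Rel s$ large, the contribution of $\Psi$ to $\mathcal D(s)$ is
\[
\int_{P_1(F)\bs P_1(\A)}\Psi'(g)\varphi_s(g)|\det g|^{s-1}d_rg.
\]
The product $\Psi'\varphi_s$ is a Schwartz function on $[\mathrm{PGL}_6]$. For any such function, \cite{DM} turns this integral into a finite sum of pairings with mirabolic Eisenstein series. These converge for $\Rel s>1$ and have a simple pole at $1$ with constant residue. Hence $(s-1)$ times the integral tends to a multiple of $\int_{[\mathrm{PGL}_6]}\Psi'\varphi_1$, which is zero. The dependence of $\varphi_s$ on $s$ is harmless, by the Banach--Steinhaus theorem.

\emph{The side of $G_D$.} Write $f$ as a finite sum of convolutions. Since $[U]$ and $[U^-]$ are compact, $B(T*f)$ is a finite sum of matrix coefficients of $T$ at smooth vectors of $L^2([G_D],\omega_\pi^{-1})$. Therefore
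\[
\mathcal D(s)=\zeta^S(6s)^{-1}\int L^S(s,\pi\times\tau)\,d\mu(\tau),
\]
where $\mu$ is a complex measure on the automorphic spectrum. It is supported on representations of bounded level, and every polynomial in the infinitesimal character is integrable for $|\mu|$.

By Langlands' spectral decomposition and \cite{BR}, each $\tau$ transfers to an isobaric representation of $\GL_6(\A)$. The transfer has the same infinitesimal character. Its cuspidal constituents have bounded conductors, and are unitary up to twists $|\det|^r$ with $|r|\le\frac52$. In view of the central characters, $L^S(s,\pi\times\tau)$ is entire unless the transfer is $\pi^\vee$. That happens only for the cuspidal representation $\pi_D^\vee$, if it exists, which has multiplicity one.

The convexity bound for Rankin--Selberg $L$-functions (see \cite{Bru}) bounds $(s-1)L^S(s,\pi\times\tau)$ on compact sets by a polynomial in the infinitesimal character of $\tau$. By dominated convergence, the limit of $(s-1)\mathcal D(s)$ is $\rho\,\mu(\{\pi_D^\vee\})=\rho B_\pi(f)$.
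\end{proof}

\begin{proof}[Proof of Proposition \ref{identity}]
We have $A_\pi(f')=\Theta(h;\varphi_{f'},\phi)$. Modulo the center, the kernel $K_{f,\pi}$ decreases rapidly in both variables. As $H\bs G_D$ is quasi-affine, such functions are absolutely integrable over $[H]$ and $[H^-]$ modulo the center \cite[Proposition A.1.1]{BP}. So $\chi(\nu(h))B_\pi(f)$ is absolutely integrable over $h\in[PD^\times]^2$. Its integral is $J(f)$, because $w_0$ conjugates $(H^-,\xi)$ to $(H,\xi)$. Now apply Lemmas \ref{isolate} and \ref{seesaw}.
\end{proof}

\subsection{The proof of Theorem \ref{global}}
Let $\sigma$ be an irreducible representation of $G(k)$ or $G_D(k)$. By a \emph{$\sigma$-distribution} we mean one of the form $f\mapsto\beta(\sigma(f))$, with $\beta$ a continuous linear form on $\sigma\widehat\otimes\sigma^\vee$. We view it as a generalized function. The next proposition is proved in Section \ref{sec:support}.

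\begin{prop}\label{support}
Let $\cT$ be a nonzero $\sigma$-distribution.
\begin{enumerate}
\item On $G(k)$, suppose that $\cT(ng)=\psi_N(n)\cT(g)$ for $n\in N^-$. Then $\cT$ is nonzero on $G^\reg(k)$.
\item On $G_D(k)$, suppose that $\cT$ transforms under $H^-$ on the left and $H$ on the right by characters extending $\xi$. Then $\cT$ is nonzero on $G_D^\reg(k)$.
\end{enumerate}
\end{prop}

Suppose that $Z(\frac12,\cdot,\cdot)$ is nonzero on $\pi\otimes\Pi(D)$. By equivariance, $Z(\frac12,\varphi,[\phi])\ne0$ for some $\varphi$ and some factorizable $\phi$. Take $S$ large. The $\varphi_{f'}$ span a nonzero $G(F_S)$-stable subspace of $\pi^{K^S}$, which is therefore dense. So $Z(\frac12,\varphi_{f'},[\phi])\ne0$ for some factorizable $f'$. As a function of one $f'_v$, this expression is a distribution as in Proposition \ref{support}(1). We can thus make $f'_v$ regular at the places of $S$, one after another, keeping the expression nonzero. Lemma \ref{transfer} and Proposition \ref{identity} give an $f$ with $J(f)\ne0$. Hence $\pi_D$ exists and $\cP_D\ne0$.

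Conversely, suppose that $\cP_D\ne0$ on $\pi_D$. For $S$ large, $J(f)\ne0$ for some factorizable $f$. By Proposition \ref{support}(2), we may take $f_v\in C_c^\infty(G_D^\reg(F_v))$ for all $v\in S$. Lemma \ref{transfer} and Proposition \ref{identity} show that $Z(\frac12,\cdot,\cdot)$ is nonzero on $\pi\otimes\Pi(D)$. This proves Theorem \ref{global}.

\subsection{A consequence for $\mathrm E_6$}
The paper \cite{PWZ} shows that a nonzero split period forces a pole at $s=\frac12$ of the Eisenstein series on $\mathrm E_6$ induced from $\pi$. We can now say exactly when that pole occurs.

\begin{cor}
Let $\chi=1$. Then $L(s,\pi,\La^3)$ is finite and nonzero at $s=\frac32$. The Eisenstein series on $\mathrm E_6$ has a pole at $s=\frac12$ if and only if condition (2) of Theorem \ref{main} holds.
\end{cor}

\begin{proof}
The local $L$-factors are finite at $\frac32$, since $c_1+c_2+c_3<\frac32$. The residue of $E(g,\Phi_s)$ at $\frac32$ is constant, and cusp forms have no symplectic period \cite{JR}. So $Z(s,\varphi,\Phi)$ is holomorphic there. The local integrals can be made nonzero at $\frac32$, by the proof of Lemma \ref{ZM}. Hence $L^S$ is finite at $\frac32$.

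The nonvanishing is a standard argument of the Langlands--Shahidi method. The residue at $\frac12$ on $\mathrm E_6$ is square integrable. Its unramified components are not generic, because a root takes the value $p_v$ on their Satake parameters \cite{Li}. So the Whittaker coefficient of the series is holomorphic at $\frac12$. This coefficient is $L^S(s+1,\pi,\La^3)^{-1}\zeta^S(2s+1)^{-1}$ times entire local factors, which can be made nonzero. Hence $L^S(\frac32,\pi,\La^3)\ne0$.

Finally, the global intertwining operator is
\[
\frac{L(s,\pi,\La^3)\zeta_F(2s)}{L(s+1,\pi,\La^3)\zeta_F(2s+1)}
\]
times an operator that is holomorphic and nonzero at $\frac12$ \cite[Theorem 4.11]{Kim}. So it has a pole exactly when $L(\frac12,\pi,\La^3)\neq0$, and Theorem \ref{main} applies.
\end{proof}

\section{The proof of Proposition \ref{support}}\label{sec:support}

\subsection{Stability under a torus}
Let $Y$ be the Zariski closure of $\supp\cT$, and $Y_0$ an irreducible component of $Y$. The points of $\supp\cT\cap Y_0$ at which $Y$ is smooth are Zariski dense in $Y_0$. Let $A$ be the diagonal torus in case (1), and the center of $(D^\times)^3$ in case (2).

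\begin{lem}\label{torus}
The variety $Y_0$ is stable under $A$ on the left, and in case (2) also on the right.
\end{lem}

\begin{proof}
The wave front set of $\cT$ consists of nilpotent covectors. This is classical for archimedean $k$, and is \cite[Theorem A]{AGS} otherwise. At a point of $\supp\cT$ where $Y$ is smooth, the wave front set contains every nonzero covector conormal to $Y$. Such a covector is orthogonal to the Lie algebra of $N^-$ or $U^-$, so the trace form places it in the corresponding parabolic subalgebra. Being nilpotent, it is orthogonal to $\operatorname{Lie}A$. Thus $\operatorname{Lie}A$ is tangent to $Y_0$ on a Zariski dense set. The right action is treated in the same way.
\end{proof}

\subsection{The group $\GL_6$}
Suppose that $Y\ne G$. Then $Y_0$ is stable under the lower Borel subgroup but not under $G$. So the vector field of left multiplication by some elementary matrix $E_{i,i+1}$ is not tangent to $Y_0$. By $A$-stability, neither is $\partial=\sum E_{i,i+1}$. Choose $g_0\in\supp\cT$ at which $Y$ is smooth and $\partial$ is transversal to $Y$.

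For archimedean $k$ we argue as in \cite{AG}. By equivariance, the Casimir equation (the holomorphic one if $k=\C$) expresses $\partial\cT$ through $\cT$ and its derivatives along $A$. These do not raise the transversal order of $\cT$ along $Y$, while $\partial$ does. This is a contradiction.

Let $k$ be non-archimedean. Choose a polynomial $P$ vanishing on $Y$ with $\partial P(g_0)\ne0$, and put $\eta_i=E_{i,i+1}P(g_0)$. The matrix
\[
X_0=\sum(-E_{i,i+1}+\eta_iE_{i+1,i})
\]
has $\tr X_0^2\ne0$. Fix $L=\varpi^{-c}M_6(\fo)$ with $c$ so large that $X_0+L^\perp$ contains no nilpotent element. For $t$ small, the character $1+tX\mapsto\psi(\tr X_0X)$ of $1+tL$ does not occur in $\sigma$, and neither does its inverse. Indeed, by the local character expansion \cite{How}, the multiplicity is a linear combination of nilpotent orbital integrals of the characteristic function of $\pm t^{-1}(X_0+L^\perp)$.

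Conjugate by a diagonal matrix. We obtain the group $K_t$ of matrices $g$ with $(g-1)_{ij}\in t^{1+j-i}\varpi^{-c}\fo$, and its character
\[
\lambda_t(g)=\psi\Big(-\sum g_{i+1,i}+t^{-2}\sum\eta_ig_{i,i+1}\Big).
\]
So $\cT$ kills every test function $f$ with $f(gx)=\lambda_t(g)f(x)$ for all $g\in K_t$. On $K_t\cap N^-$ we have $\lambda_t=\psi_N^{-1}$. By the Iwahori factorization and the equivariance of $\cT$, it is enough that $f$ satisfy this rule for the upper triangular $g\in K_t$.

Let $f_1$ be supported in a small fixed neighborhood of $g_0$, with $\cT(f_1)\ne0$. Let $f$ be the product of $f_1$, of $\psi(t^{-2}P)$, and of the characteristic function of the points within distance $|t|^{3/2}$ of $Y(k)$. Then $\cT(f)=\cT(f_1)$. For $t$ small, $f_1$ and this tube are invariant under the upper triangular part of $K_t$. On the tube, a diagonal element of $K_t$ changes $P$ by $O(|t|^{5/2})$, since it preserves $Y$. An upper unipotent $g\in K_t$ changes $P$ by $\sum g_{i,i+1}E_{i,i+1}P+O(|t|^3)$, and $E_{i,i+1}P$ is close to $\eta_i$ on the support of $f_1$. Thus $f$ satisfies the rule, and $\cT(f)=0$. This contradiction proves (1).

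\subsection{The group $\GL_3(D)$: the open set $\Delta_1\ne0$}
Suppose that $\cT$ vanishes on $G_D^\reg(k)$. We show first that it vanishes where $\Delta_1\neq0$.

For $\rho\in C_c^\infty(k^\times)$, view $\cT_\rho=\rho(\Nrd)\cT$ as a tempered distribution on $M_3(D)$. Let $\Psi\in\cS(M_3(D))$, and let $\mu$ be a character of $k^\times$, composed with $\Nrd$. By the functional equation of \cite{GJ}, $\sigma(\hat\Psi\mu)$ is a meromorphic scalar multiple of $\sigma((\Psi\mu^{-1}|\Nrd|^6)^\vee)$. Suppose that $\Psi$ is supported where the lower right $1\times1$ and $2\times2$ blocks are invertible. Then $\Psi^\vee$ is supported in $G_D^\reg$. By continuation and Mellin inversion, $\cT_\rho(\hat\Psi)=0$.

On $\Delta_1\ne0$, write matrices as $u^-\diag(x,X)u$, with $x\in D^\times$ and $X=\mm abcd\in M_2(D)$. By equivariance, $\cT_\rho$ is given there by a distribution $\cT'$ in $(x,X)$. It is tempered in $X$ and supported on $q(a)=0$. Let $\cT''$ be its Fourier transform in $X$, with dual variable $E=\mm{E_{11}}{E_{12}}{E_{21}}{e}$. Then
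\begin{equation}\label{dual}
\cT''\text{ vanishes where }q(e)\Nrd(E)\ne0.
\end{equation}
To see this, extend a test function in $(x,X)$ to $M_3(D)$ by a compactly supported function of $(u^-,u)$. The lower right block differs from $X$ by a translation depending only on the other blocks. So the support in $E$ of the Fourier transform is not enlarged, and the previous paragraph applies.

Let $\cT^\flat$ be the Fourier transform of $\cT'$ in $d$ alone, with kernel $\psi(-\tr de)$. The remaining equivariance says that, for $u\in D$, the substitution $b\mapsto b+au$ multiplies $\cT^\flat$ by $\psi(\tr((1-ec)u))$. Likewise $c\mapsto c+ua$ multiplies it by $\psi(\tr(u(1-be)))$. Take $u\in\bar aD$ in the first rule and $u\in D\bar a$ in the second. On $q(a)=0$ these substitutions are trivial. Hence on $\supp\cT^\flat$,
\begin{equation}\label{relations}
ec\bar a=\bar a=\bar abe.
\end{equation}
For archimedean $k$, one differentiates the two rules and uses that a high power of $q(a)$, and of its complex conjugate, kills $\cT^\flat$.

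From \eqref{relations} we get $\bar ab\bar a=\bar abec\bar a=\bar ac\bar a$. As $q(a)=0$, this means $(a,b)=(a,c)$. Since $\rho$ is arbitrary, this equation holds on $\supp\cT\cap\{\Delta_1\ne0\}$, hence on $Y\cap\{\Delta_1\ne0\}$. By Lemma \ref{torus} we may scale $c$ without changing $a$ or $b$. Therefore $(a,b)=(a,c)=0$.

Consider a point of $\supp\cT^\flat$ with $a\ne0$. Then $D$ is split, and using $D^\times\times D^\times$ we may assume $a=\diag(1,0)$. Now $b_{22}=c_{22}=0$, and \eqref{relations} gives
\[
e_{11}=0,\qquad e_{21}c_{12}=1,\qquad b_{21}e_{12}=1.
\]
So at such a point $q(e)\ne0$ and $\tr(ae)=0$.

In particular $\tr(ae)=0$ on all of $\supp\cT^\flat$. Hence $\cT''$ is constant, or polynomial if $k$ is archimedean, along the lines $E_{11}+ke$. Where $q(e)\neq0$, the restriction of $\Nrd E$ to each such line is a polynomial of degree exactly two. By \eqref{dual}, $\cT''$ vanishes on $q(e)\ne0$, and then so does $\cT^\flat$. By the previous paragraph, $\cT^\flat$ is supported on $a=0$. We may now take any $u\in D$ in the first rule, and we find $ec=1$ on the support. Hence $\cT^\flat=0$.

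So $\cT$ vanishes on $\Delta_1\ne0$. Inversion, followed by conjugation by an antidiagonal matrix with alternating signs, preserves our hypotheses and exchanges the conditions $\Delta_1\neq0$ and $\Delta_2\ne0$. Therefore $\Delta_1=\Delta_2=0$ on $Y$.

\subsection{The group $\GL_3(D)$: the remaining locus}
Let $g$ be the generic point of $Y_0$. On $\mathfrak h^-=\operatorname{Lie}H^-$, let $\tau_1,\tau_2$ be the reduced traces of the two subdiagonal entries. On $\mathfrak h'=\Ad(g)\operatorname{Lie}H$, let $\tau_1',\tau_2'$ be the analogous forms.

A nilpotent $X\in\mathfrak h^-\cap\mathfrak h'$ gives, over an open subset of $Y_0$, a family of unipotent subgroups of the stabilizers in $H^-\times H$. The equivariance character must be trivial on them at the points of $\supp\cT$. For non-archimedean $k$ this follows from \cite[Theorem 6.9]{BZ1}. For archimedean $k$, the corresponding vector field vanishes along $Y_0$ and is nilpotent on the normal bundle. So it acts nilpotently on distributions supported on $Y_0$, and cannot have a nonzero eigenvalue (compare \cite{JSZ}).

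Thus $(\tau_1+\tau_2-\tau'_1-\tau_2')(X)=0$. The group $A\times A$ preserves $Y_0$ and scales these four forms independently. Hence
\begin{equation}\label{tau}
\tau_1(X)=\tau_2(X)=\tau_1'(X)=\tau'_2(X)=0\qquad\text{for every nilpotent }X\in\mathfrak h^-\cap\mathfrak h'.
\end{equation}

Extend scalars if necessary to split $D$. Let $(F_i)$ and $(F'_j)$ be the flags of type $(2,2,2)$ fixed by $H^-$ and $gHg^{-1}$. Choose a decomposition $\bigoplus V_{ij}$ of the six-dimensional space that splits both flags, and put $n_{ij}=\dim V_{ij}$. All row and column sums of $(n_{ij})$ are $2$. The group $H^-$ comes with identifications $\iota\colon\mathrm{gr}_i\to\mathrm{gr}_{i+1}$. Up to numbering, on the nilradical $\tau_i(X)$ is the trace of $X\iota$ on $\mathrm{gr}_i$.

On the intersection of the two nilradicals, \eqref{tau} is a linear condition, so it survives the extension of scalars. Apply it to $X\in\operatorname{Hom}(V_{i+1,j},V_{ij'})$ with $j'<j$. It shows that $\iota$ preserves the filtrations induced by $F'$. In the same way $\iota'\colon\mathrm{gr}'_j\to\mathrm{gr}'_{j+1}$ preserves those induced by $F$. Therefore
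\[
n_{11}\le n_{21}\le n_{31},\qquad n_{13}\ge n_{23}\ge n_{33}.
\]
The equations $\Delta_1=\Delta_2=0$ say that $n_{31}\le1$ and $n_{13}\le1$. The only solution is
\[
(n_{ij})=\begin{pmatrix}0&1&1\\1&0&1\\1&1&0\end{pmatrix}.
\]
If $D$ is a division algebra, the upper left entry vanishes on $\supp\cT$, hence on $Y$. Then $n_{31}=0$, a contradiction.

Let $D$ be split, so that no extension of scalars was needed. The maps $\iota$ identify the three lines $V_{12}$, $V_{21}$ and $V_{31}$. So there is an $X$, made up of three isomorphisms
\[
V_{13}\to V_{12},\qquad V_{23}\to V_{21},\qquad V_{32}\to V_{31},
\]
that induces the same nilpotent endomorphism on each $\mathrm{gr}_i$. It lies in $\mathfrak h^-$. It lowers the flag $F'$, so it also lies in $\mathfrak h'$. The map $\mathrm{gr}'_3\to\mathrm{gr}_2'$ that it induces sends $V_{13}$ onto $V_{12}$ and kills $V_{23}$, while $\iota'$ sends $V_{12}$ onto $V_{13}$. So $X\iota'$ has nonzero trace on $\mathrm{gr}'_2$, contrary to \eqref{tau}.

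Hence $Y$ is empty. This proves Proposition \ref{support}, and with it Theorems \ref{global} and \ref{main}.

\begin{thebibliography}{JPSS}

\bibitem[AG]{AG} A. Aizenbud, D. Gourevitch, \emph{Vanishing of certain equivariant distributions on spherical spaces}, Math. Z. 279 (2015).

\bibitem[AGS]{AGS} A. Aizenbud, D. Gourevitch, E. Sayag, \emph{$\mathfrak z$-finite distributions on $p$-adic groups}, Adv. Math. 285 (2015).

\bibitem[BR]{BR} A. I. Badulescu, D. Renard, \emph{Unitary dual of $\GL(n)$ at archimedean places and global Jacquet--Langlands correspondence}, Compos. Math. 146 (2010).

\bibitem[BZ1]{BZ1} I. N. Bernstein, A. V. Zelevinsky, \emph{Representations of the group $\GL(n,F)$ where $F$ is a non-archimedean local field}, Russian Math. Surveys 31 (1976).

\bibitem[BZ2]{BZ2} I. N. Bernstein, A. V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups I}, Ann. Sci. \'Ecole Norm. Sup. 10 (1977).

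\bibitem[BP]{BP} R. Beuzart-Plessis, \emph{Comparison of local relative characters and the Ichino--Ikeda conjecture for unitary groups}, J. Inst. Math. Jussieu 20 (2021).

\bibitem[Bru]{Bru} F. Brumley, \emph{Effective multiplicity one on $\GL_N$ and narrow zero-free regions for Rankin--Selberg $L$-functions}, Amer. J. Math. 128 (2006).

\bibitem[CHH]{CHH} M. Cowling, U. Haagerup, R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).

\bibitem[DM]{DM} J. Dixmier, P. Malliavin, \emph{Factorisations de fonctions et de vecteurs ind\'efiniment diff\'erentiables}, Bull. Sci. Math. 102 (1978).

\bibitem[GQT]{GQT} W. T. Gan, Y. Qiu, S. Takeda, \emph{The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula}, Invent. Math. 198 (2014).

\bibitem[GR]{GR} D. Ginzburg, S. Rallis, \emph{The exterior cube $L$-function for $\GL(6)$}, Compositio Math. 123 (2000).

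\bibitem[GJ]{GJ} R. Godement, H. Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math. 260, Springer, 1972.

\bibitem[HK]{HK} M. Harris, S. Kudla, \emph{On a conjecture of Jacquet}, in Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004; arXiv:math/0111238.

\bibitem[HS]{HS} H. Hecht, W. Schmid, \emph{Characters, asymptotics and $\mathfrak n$-homology of Harish-Chandra modules}, Acta Math. 151 (1983).

\bibitem[HO]{HO} V. Heiermann, E. Opdam, \emph{On the tempered $L$-function conjecture}, Amer. J. Math. 135 (2013).

\bibitem[How]{How} R. Howe, \emph{The Fourier transform and germs of characters}, Math. Ann. 208 (1974).

\bibitem[Ich]{Ich} A. Ichino, \emph{On the regularized Siegel--Weil formula}, J. Reine Angew. Math. 539 (2001).

\bibitem[J1]{J1} H. Jacquet, \emph{Smooth transfer of Kloosterman integrals}, Duke Math. J. 120 (2003).

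\bibitem[J2]{J2} H. Jacquet, \emph{Kloosterman identities over a quadratic extension}, Ann. of Math. 160 (2004).

\bibitem[J3]{J3} H. Jacquet, \emph{Archimedean Rankin--Selberg integrals}, Contemp. Math. 489 (2009).

\bibitem[J4]{J4} H. Jacquet, \emph{Distinction by the quasi-split unitary group}, Israel J. Math. 178 (2010).

\bibitem[JPSS]{JPSS} H. Jacquet, I. Piatetski-Shapiro, J. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983).

\bibitem[JR]{JR} H. Jacquet, S. Rallis, \emph{Symplectic periods}, J. Reine Angew. Math. 423 (1992).

\bibitem[JSZ]{JSZ} D. Jiang, B. Sun, C.-B. Zhu, \emph{Uniqueness of Ginzburg--Rallis models: the Archimedean case}, Trans. Amer. Math. Soc. 363 (2011).

\bibitem[Kim]{Kim} H. Kim, \emph{On local $L$-functions and normalized intertwining operators}, Canad. J. Math. 57 (2005).

\bibitem[KR]{KR} S. Kudla, S. Rallis, \emph{A regularized Siegel--Weil formula: the first term identity}, Ann. of Math. 140 (1994).

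\bibitem[LM]{LM} E. Lapid, Z. Mao, \emph{On the asymptotics of Whittaker functions}, Represent. Theory 13 (2009).

\bibitem[Li]{Li} J.-S. Li, \emph{Some results on the unramified principal series of $p$-adic groups}, Math. Ann. 292 (1992).

\bibitem[PWZ]{PWZ} A. Pollack, C. Wan, M. Zydor, \emph{A $\mathrm G_2$-period of a Fourier coefficient of an Eisenstein series on $\mathrm E_6$}, arXiv:1804.07227.

\bibitem[Sha]{Sha} F. Shahidi, \emph{A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups}, Ann. of Math. 132 (1990).

\bibitem[SZ]{SZ} B. Sun, C.-B. Zhu, \emph{Conservation relations for local theta correspondence}, J. Amer. Math. Soc. 28 (2015).

\bibitem[Wal]{Wal} N. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.

\bibitem[Wan]{Wan} C. Wan, \emph{Multiplicity one theorem for the Ginzburg--Rallis model: the tempered case}, arXiv:1608.03840.

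\bibitem[WZ]{WZ} C. Wan, L. Zhang, \emph{Periods of automorphic forms associated to strongly tempered spherical varieties}, arXiv:2102.03695.

\bibitem[Zha]{Zha} L. Zhang, \emph{The exterior cubic $L$-function of $\mathrm{GU}(6)$ and unitary automorphic induction}, arXiv:1903.04322.

\end{thebibliography}
\end{document}
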